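\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools, amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hP}{\widehat{\mathbb{P}}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\Var}{Var}

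\title{Sharp noise sensitivity of Brownian last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Perturb the environment of Brownian last passage percolation of size $n$ by running the Ornstein--Uhlenbeck dynamics for time $s$. We prove that the last passage values before and after the perturbation decorrelate if and only if $s\gg n^{-1/3}$. More precisely, the Wiener chaos expansion of the last passage value is carried by degrees of order $n^{1/3}$. Above the threshold, the two environments converge to independent directed landscapes.

As applications, we show that every scaling limit of the dynamics at the critical time scale is mixing, and that resampling unit blocks of the environment has the same threshold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $B=(B_k)_{k\in\Z}$ be independent two-sided standard Brownian motions. For reals $x\le y$ and integers $i<j$, the \textbf{Brownian last passage percolation} (BLPP) value is
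\begin{equation}\label{eq:T}
T(x,i;y,j)=\max_{x=z_i\le z_{i+1}\le\dots\le z_j=y}\ \sum_{k=i+1}^{j}\big(B_k(z_k)-B_k(z_{k-1})\big),
\end{equation}
and a maximiser is called a \textbf{geodesic}. Put $M_n=T(0,0;n,n)$. For $t<t'$, with $i=\lfloor tn\rfloor$ and $j=\lfloor t'n\rfloor$, put
\[
\cL_n(x,t;y,t')=n^{-1/3}\Big(T(i+2xn^{2/3},i;\,j+2yn^{2/3},j)-2(j-i)-2(y-x)n^{2/3}\Big).
\]
By \cite{DOV}, $\cL_n$ converges in law to the \textbf{directed landscape} $\cL$, the central limit object of the KPZ universality class.

A long line of work compares the spatial profiles of these models with Brownian motion, including the Radon--Nikodym derivative estimates of Tassopoulos and Sarkar for inhomogeneous BLPP \cite{TS}. The purpose of such comparisons is to control rare events, such as near ties between distant paths. These events govern how the model responds when its environment is perturbed, and that response is our subject.

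Let $B'$ be an independent copy of $B$ and set
\[
B^s=e^{-s}B+\sqrt{1-e^{-2s}}\,B'.
\]
This is the state of the Ornstein--Uhlenbeck dynamics after time $s$. Ganguly and Hammond \cite{GH} showed that the geodesics in $B$ and $B^s$ stop overlapping at $s=n^{-1/3+o(1)}$, and that $M_n$ is stable for $s\ll n^{-1/3}$. Their results leave open whether $M_n$ decorrelates beyond that time. Loss of overlap does not imply this. The covariance at time $s$ is an integral of the expected overlap over all later times, so an overlap of order $n^{2/3}$ at times of order one would keep the correlation positive. Our main result settles the question.

\begin{theorem}[Sharp noise sensitivity]\label{thm:main}
Let $s_n\ge0$. Then $\Corr\big(M_n(B),M_n(B^{s_n})\big)$ tends to $0$ if and only if $n^{1/3}s_n\to\infty$, and tends to $1$ if and only if $n^{1/3}s_n\to0$. If $n^{1/3}s_n\to\infty$, then
\[
\big(\cL_n(B),\cL_n(B^{s_n})\big)\longrightarrow(\cL,\cL')
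\]
in law, uniformly on compact sets, where $\cL$ and $\cL'$ are independent directed landscapes.
\end{theorem}

This follows from a description of the Fourier spectrum of $M_n$. Let $\Pi_k$ be the projection on the $k$-th Wiener chaos.

\begin{theorem}[Location of the spectrum]\label{thm:spectrum}
We have
\[
\lim_{\delta\searrow0}\ \liminf_{n\to\infty}\ \frac1{\Var M_n}\sum_{\delta n^{1/3}\le k\le n^{1/3}/\delta}\E\big[(\Pi_kM_n)^2\big]=1 .
\]
\end{theorem}

The difficulty is to exclude low degrees. We encode the chaos expansion by a random finite set $\cS\subset\R\times\Z$, the spectral sample, and examine $\cS$ near its highest point on a sequence of scales. The chance that the highest point lies in a given box is controlled by the chance that two geodesics with a common past and independent futures both visit that box. This is a cone exit problem for three Brownian motions, and its exponent balances the number of boxes exactly. No power can be lost here, so an $L^p$ comparison with Brownian motion would not suffice. We use the boundedness of the Wiener density of the Airy process \cite{Dau}.

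The second ingredient is that all geodesics crossing a box use a thin skeleton, which can be located from a slightly noisy copy of the environment. By Cauchy--Schwarz, two conditionally independent geodesics that visit the same box then overlap substantially. Together these facts show that, if the low part of the spectrum had positive mass, a bounded monotone quantity would drop by a fixed amount on each of arbitrarily many scales.

\subsection{Organisation of the paper}
Sections \ref{sec:notation} and \ref{sec:prelim} fix notation and collect the results we quote. Section \ref{sec:replica} treats geodesics with a common past, and Section \ref{sec:skeleton} constructs the skeleton. Theorems \ref{thm:main} and \ref{thm:spectrum} are proved in Section \ref{sec:main}. Applications are in Section \ref{sec:appl}. Three auxiliary estimates are proved in the Appendix.

\subsection{Related work}
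Noise sensitivity was introduced in \cite{BKS}. For critical planar percolation the sharp threshold is due to Garban, Pete and Schramm \cite{GPS}; see also \cite{TV}. Theorem \ref{thm:spectrum} is the counterpart of their result for BLPP. From \cite{GPS} we borrow the idea of showing that a spectral sample which meets a box has many points there.

Chatterjee \cite{Cha} related superconcentration to chaos of the maximiser. The transition for geodesics is studied in \cite{GH,ADS}. Ahlberg, Hillairet and Simenhaus \cite{AHS} proved noise sensitivity of geometric last passage times by the method of \cite{BKS}, which does not reach polynomially small noise. Himwich and Parekh \cite{HP} showed that the directed landscape is a black noise. Bhatia \cite{Bha} recently obtained a non-trivial dynamics on the directed landscape. To our knowledge, full decorrelation at the threshold $n^{-1/3}$ had not been proved for any last passage model.

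Brownian comparisons appear in \cite{CH,CHH,SV,Dau,TS,TS2}. The use of near ties, scale by scale, to prove stability of geodesics is due to \cite{GH}; see also \cite{Bha}. Section \ref{sec:skeleton} proves the form of stability that we need. It uses the comparison with stationary profiles of \cite{CP} and an independence property of queues exploited in \cite{BBS}.

\section{Notation}\label{sec:notation}

Constants $c,C$ are positive and may change from line to line. We write $O(R^{-\infty})$ for a quantity that is $O(R^{-p})$ for every $p$. Brownian motions have rate one unless stated otherwise. For functions on an interval, $f\preceq f'$ means that $f'-f$ is non-decreasing.

We give $\mathbb X=\R\times\Z$ the product $|\cdot|$ of Lebesgue and counting measure, and regard $dB$ as white noise on $\mathbb X$. Cardinality is denoted by $\#$. A path in \eqref{eq:T} is identified with the set $\bigcup_k[z_{k-1},z_k]\times\{k\}$, and $z_k$ is its \emph{position at level $k$}. We write $\Gamma$ for the geodesic of $M_n$, and
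\[
F=F_n=\cL_n(0,0;0,1)=n^{-1/3}(M_n-2n).
\]
The \emph{scaled coordinates} of $(z,k)\in\mathbb X$ are $\big((z-k)/(2n^{2/3}),\,k/n\big)$. For $D\ge3$, $\cR_D$ is the set of points with scaled coordinates in $[-D,D]\times(1/D,1-1/D]$.

For $\rho:\mathbb X\to[0,1]$, a \emph{$\rho$-copy} of $B$ is an environment $\tilde B$ with $d\tilde B=\rho\,dB+\sqrt{1-\rho^2}\,dB'$. For $A\subset\mathbb X$, $B^A$ is obtained from $B$ by resampling the white noise in $A$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Last passage percolation}
Last passage values obey the composition law $T(x,i;y,j)=\max_z\big(T(x,i;z,k)+T(z,k;y,j)\big)$ for $i<k<j$. Planarity gives
\begin{equation}\label{eq:quad}
T(x,i;\cdot,j)\preceq T(x',i;\cdot,j),\qquad T(\cdot,i;y,j)\preceq T(\cdot,i;y',j)\qquad(x\le x',\ y\le y').
\end{equation}
For fixed endpoints the geodesic is almost surely unique. Every geodesic between the same levels whose endpoints both lie on one side of it then stays weakly on that side. We call this \emph{ordering}.

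If $\tilde B$ is a $\rho$-copy with $\rho$ constant, then $T=T(x,i;y,j)$ satisfies
\begin{equation}\label{eq:gauss}
\PP\big(|T(B)-T(\tilde B)|>u\big)\le2\exp\Big(-\frac{u^2}{4(1-\rho)(y-x)}\Big).
\end{equation}
To see this, write the two environments as $aW\pm bW'$ with $W,W'$ independent and $b^2=(1-\rho)/2$. Given $W$, the difference is an odd $2b\sqrt{y-x}$-Lipschitz function of $W'$, so Gaussian concentration applies.

\subsection{The directed landscape}
We use the translation and scaling invariance of $\cL$, and the following known results.

\begin{proposition}\label{prop:DL}
\begin{enumerate}
\item[(a)] \cite{DOV} Jointly in law, $\cL_n\to\cL$ uniformly on compact sets, and $\Gamma$, in scaled coordinates, converges uniformly to the geodesic of $\cL$ from $(0,0)$ to $(0,1)$. The H\"older-$\frac12$ norm of this geodesic has all moments.
\item[(b)] \cite[Corollary 10.7]{DOV} There is a random variable $\mathfrak C$ with all moments such that $|\cL(x,0;y,1)+(x-y)^2|\le\mathfrak C\log^2(2+|x|+|y|)$ for all $x,y$.
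\item[(c)] \cite{Bar,LR} We have $\sup_n\E|F_n|^p<\infty$ for all $p$. In particular, $\Var F_n$ has a positive finite limit.
\item[(d)] \cite{Dau} On every compact interval, the increments of $\cL(0,0;\cdot,1)$ and of $\cL(\cdot,0;0,1)$ have a bounded density with respect to rate two Brownian motion.
\end{enumerate}
\end{proposition}

For (d), \cite[Theorem 1.1]{Dau} bounds the density on $[0,t]$ at a path $f$ by $C\exp(-c|f(t)|^{3/2})$. Translating the interval adds a linear drift, and this bound absorbs the resulting Cameron--Martin factor.

\subsection{The spectral sample}
Expand $F=\E F+\sum_{k\ge1}I_k(f_k)$ in multiple Wiener integrals with symmetric kernels.

\begin{definition}[Spectral measure]
The \textbf{spectral measure} $\hP=\hP_n$ is the measure on non-empty finite sets $\cS\subset\mathbb X$ given by
\[
\hE\,\phi(\cS)=\sum_{k\ge1}k!\int_{\mathbb X^k}\phi(\{p_1,\dots,p_k\})\,f_k(p_1,\dots,p_k)^2\,dp .
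\]
Its total mass is $\Var F$, and $\hP(\#\cS=k)=\E(\Pi_kF)^2$. We write $\rho(\cS)=\prod_{p\in\cS}\rho(p)$.
\end{definition}

\begin{lemma}\label{lem:spec}
Let $B^*$ be a $\rho$-copy and $\tilde B$ a $\sqrt\rho$-copy of $B$. Put $\Phi(\tilde B)=\E[F\mid\tilde B]$. For measurable $A\subset\mathbb X$,
\begin{align}
\hE\,\rho(\cS)&=\Cov\big(F(B),F(B^*)\big),\label{eq:s1}\\
\hE\big[\rho(\cS);\,\cS\cap A\ne\emptyset\big]&=\E\big(\Phi(\tilde B)-\Phi(\tilde B^A)\big)_+^2,\label{eq:s2}\\
n^{2/3}\,\hE\sum_{p\in\cS\cap A}\rho(\cS\setminus\{p\})&=\int_A\E\big[\PP(p\in\Gamma\mid\tilde B)^2\big]dp=\E|\Gamma(B)\cap\Gamma(B^*)\cap A|.\label{eq:s3}
\end{align}
In particular $\hE\,\#\cS=n^{1/3}$.
\end{lemma}

\begin{proof}
Conditioning on a $\rho$-copy multiplies the $k$-th kernel by $\rho^{\otimes k}$. This gives \eqref{eq:s1}, and shows that $\Phi$ has spectral measure $\rho(\cS)\hP$. The left side of \eqref{eq:s2} is therefore $\frac12\E(\Phi(\tilde B)-\Phi(\tilde B^A))^2$, and the difference is symmetric. As the geodesic is unique, the Malliavin derivative of $F$ is $n^{-1/3}\one_\Gamma(p)$, see \cite[Section 2.1]{Nua}. It also equals $\sum_kkI_{k-1}(f_k(p,\cdot))$, which gives \eqref{eq:s3}. Finally take $\rho=1$ and $A=\mathbb X$, and use $|\Gamma|=n$.
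\end{proof}

\begin{lemma}\label{lem:local}
We have $\lim_{D\to\infty}\limsup_n\hP(\cS\not\subset\cR_D)=0$.
\end{lemma}

\begin{proof}
The mass of sets with a point of scaled time outside $(1/D,1-1/D]$ is at most $\E\big(F-\cL_n(0,1/D;0,1-1/D)\big)^2$. This is small by continuity of $\cL$ and Proposition \ref{prop:DL}(a),(c). Let $A$ be the set of points with scaled position outside $[-D,D]$. By \eqref{eq:s2},
\[
\hP(\cS\cap A\neq\emptyset)\le\E\big[(F(B)-F(B^A))^2;\,\Gamma\cap A\ne\emptyset\big],
\]
which is small for the same reasons.
\end{proof}

\subsection{Stationary profiles}
Only increments of the processes below matter.

\begin{definition}[Queueing pair]
Let $f$ and $A$ be independent two-sided Brownian motions with drifts $\alpha$ and $\alpha+\mu$, where $\mu>0$. Put
\[
U=A-f,\qquad \bar U(x)=\sup_{y\le x}U(y),\qquad f'=f+\bar U,\qquad q=\bar U-U .
\]
We call $(f,f')$ a \textbf{queueing pair} with gap $\mu$, and $q$ its queue length.
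\end{definition}

Thus $f\preceq f'$, the measure $d(f'-f)$ is supported on $\{q=0\}$, and $q(x)$ is exponential with rate $\mu$. The Brownian Burke theorem \cite{HW,OY} says that $U^*=2\bar U-U$ has the same increments in law as $U$. Also $\bar U(x)=\inf_{y\ge x}U^*(y)$, and $A+f$ is independent of $U$. It follows that $f'$ is a Brownian motion with drift $\alpha+\mu$, and that:
\begin{enumerate}
\item[(Q1)] the increments of $f'$ to the left of $x$, the variable $q(x)$, and the increments of $f$ to the right of $x$ are independent;
\item[(Q2)] $(f'(-\,\cdot),f(-\,\cdot))$ is again a queueing pair with gap $\mu$.
\end{enumerate}

\begin{proposition}[Busemann functions, \cite{SS1,SS2}]\label{prop:buse}
For $\theta\in(-1,1)$ there are functions $(h^\theta_m)_{m\in\Z}$ of the environment with the following properties. The increments of $h_m^\theta$ depend only on $(B_k)_{k\le m}$, and are those of a Brownian motion with drift $1+\theta$. For $k\ge1$,
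\begin{equation}\label{eq:evol}
h^\theta_m(x)=\max_{y\le x}\big(h^\theta_{m-k}(y)+T(y,m-k;x,m)\big),
\end{equation}
and $h^\theta_m(x)-h^\theta_{m-k}(x)$ is Gamma distributed with shape $k$ and rate $1+\theta$. For $\theta<\theta'$, $(h^\theta_m,h^{\theta'}_m)$ has the law of a queueing pair with gap $\theta'-\theta$.
\end{proposition}

Rotating the environment by a half turn gives profiles $g_m^\theta$ with drift $-1+\theta$, whose increments depend only on $(B_k)_{k>m}$. By (Q2) they also form queueing pairs for $\theta<\theta'$. The next lemma is proved in Section \ref{app:exit}.

\begin{lemma}\label{lem:sandwich}
Let $k\ge1$, $0<\mu\le1/2$ and $x_0\in\R$. With probability at least $1-4e^{-c\mu^3k}$, on the interval $[x_0-\mu k/4,\,x_0+\mu k/4]$ we have
\[
h_m^{-\mu}\preceq T(x_0-k,m-k;\cdot,m)\preceq h_m^{\mu},\qquad g_m^{-\mu}\preceq T(\cdot,m;x_0+k,m+k)\preceq g_m^{\mu}.
\]
\end{lemma}

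\section{Geodesics with a common past: Brownian comparison estimates}\label{sec:replica}

This section bounds, up to a constant factor, the probability that two geodesics with a common past and independent futures visit the same box.

From now on $\eps$ is a negative power of $8$, and $L=\eps^{-2/3}$. An \emph{$\eps$-slab} $I$ consists of the lines with scaled time in an interval $(t,t+\eps]$, where $t\in\eps\Z\cap[0,1)$. An \emph{$\eps$-box} $Q\subset I$ consists of the points of $I$ with scaled position in $[x_Q,x_Q+\eps^{2/3})$, where $x_Q\in\eps^{2/3}\Z$. The \emph{local coordinate} of a scaled position $x$ is $(x-x_Q)L$. Let $\mathcal B_{\eps,D}$ be the family of boxes whose defining rectangles meet $[-D,D]\times[1/D,1-1/D]$. It covers $\cR_D$, and
\begin{equation}\label{eq:count}
\#\mathcal B_{\eps,D}\le C_D\,\eps^{-5/3}.
\end{equation}

Fix $Q\subset I$, and let $\tilde B$ be any $\rho$-copy of $B$. Let $(B^Q,\tilde B^Q)$ be obtained by resampling the pair $(B,\tilde B)$ in $Q$. Let $\cH$ be generated by these four environments on and below $I$. Let $x,y$ be the local coordinates at which $\Gamma=\Gamma(B)$ enters and leaves $I$, and define
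\[
\Delta=\eps^{-1/3}\big(F(B)-F(B^Q)\big)_+,\qquad Y=\one\{\Gamma\cap Q\ne\emptyset\}\big(1+\min(|x|+|y|,L)+\Delta\big).
\]
If $\Gamma$ avoids $Q$ then $\Delta=0$, so $\Delta\le Y$.

\begin{proposition}\label{prop:replica}
For every $D$ there are $C_D$ and $\eps_D>0$ such that the following holds for $\eps\le\eps_D$ and $Q\in\mathcal B_{\eps,D}$. Let $E_n$ be events determined by the four environments on $I$, with $\limsup_n\PP(E_n)\le\zeta\le1$. Then
\[
\limsup_{n\to\infty}\E\Big[\one_{E_n}\,\E[Y^2\mid\cH]^2\Big]\le C_D\,\zeta^{1/2}\eps .
\]
\end{proposition}

\begin{proof}
Sample the lines above $I$ twice, independently, and mark the resulting objects with $i=1,2$. The expectation to be bounded is $\E[\one_{E_n}Y_1^2Y_2^2]$. Define
\begin{align*}
H(x)&=\eps^{-1/3}\big(\cL_n(0,0;x_Q+x/L,t)-\cL_n(0,0;x_Q,t)\big),\\
S(x,y)&=\eps^{-1/3}\cL_n(x_Q+x/L,t;x_Q+y/L,t+\eps)+(x-y)^2,\\
G_i(y)&=\eps^{-1/3}\big(\cL_n^{(i)}(x_Q+y/L,t+\eps;0,1)-\cL_n^{(i)}(x_Q,t+\eps;0,1)\big).
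\end{align*}
Let $S^Q$ be the analogue of $S$ in $B^Q$. The processes $H,G_1,G_2$ and the environments on $I$ are independent, and $(x_i,y_i)$ maximises
\begin{equation}\label{eq:var}
H(x)+S(x,y)-(x-y)^2+G_i(y).
\end{equation}
By Proposition \ref{prop:DL}(a),(d) and Brownian scaling, $(H,G_1,G_2)$ converges in law on $[-L,L]$. The limit has density at most $C_D$ with respect to three independent two-sided rate two Brownian motions. This bound does not depend on $\eps$ or $Q$.

\emph{Step 1: regular scales.} Fix a large absolute power of two $R_0$. Call a power of two $R\in[R_0,L]$ \emph{regular} if:
\begin{enumerate}
\item[(R1)] $|f(x)-f(y)|\le R^{1/10}(1+|x-y|)$ for $f\in\{H,G_1,G_2\}$ and $x,y\in[-R,R]$;
\item[(R2)] $|S|,|S^Q|\le R^{1/10}$ on $[-R,R]^2$;
\item[(R3)] the geodesic across $I$ from local coordinate $R/4$ to $R/4$ stays strictly to the right of $Q$, and the one from $-R/4$ to $-R/4$ stays strictly to its left.
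\end{enumerate}
By Proposition \ref{prop:DL}, each condition fails with upper limiting probability $O(R^{-\infty})$.

Let $\mathcal E$ be the event that $L$ is not regular, or that some $\Gamma_i$ meets $Q$ while $\max(|x_i|,|y_i|)>L$. In the second case $\Gamma_i$ moves a scaled distance of at least $1/2$ in time $\eps$. Hence $\limsup_n\PP(\mathcal E)=O(L^{-\infty})$. By Proposition \ref{prop:DL}(c), all moments of $Y_i/L$ are bounded. H\"older's inequality now shows that $\mathcal E$ contributes at most $\zeta^{1/2}O(L^{-\infty})$.

Off $\mathcal E$, let $R_*$ be the smallest scale such that all scales in $[R_*,L]$ are regular.

\emph{Step 2: a deterministic implication.} Suppose that $\mathcal E$ fails and $\Gamma_i$ meets $Q$. Let $R\ge R_*$ be the smallest scale with $x_i,y_i\in[-R,R]$. Comparing $(x_i,y_i)$ with $(y_i,y_i)$ in \eqref{eq:var} gives
\[
(x_i-y_i)^2\le R^{1/10}(3+|x_i-y_i|),
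\]
so $|x_i-y_i|\le3R^{1/10}$. If $R>R_*$, then $x_i,y_i$ are both at least $R/4$ or both at most $-R/4$. By (R3) and ordering, $\Gamma_i$ would avoid $Q$. Thus $R=R_*$. Since $\Delta_i\le(S-S^Q)_+(x_i,y_i)$, we get $Y_i\le5R$.

Next compare $(x_i,y_i)$ with $(z,z)$, for $R\le|z|\le L$. This gives
\[
(H+G_i)(z)\le5R^{11/10}+(2|z|)^{1/10}.
\]
Also $|(H+G_i)(\pm R)|\le4R^{11/10}$. If both geodesics meet $Q$, then the event
\[
\mathcal C_R=\Big\{(H+G_i)(\pm(R+u))-(H+G_i)(\pm R)\le R^2+u^{1/4}\ \text{ for }0\le u\le L-R\Big\}
\]
occurs with $R=R_*$, where the inequality is required for $i=1,2$ and both signs.

\emph{Step 3: summation.} For Brownian motions the two signs give independent events, and both are independent of the increments on $[-R,R]$. By Lemma \ref{lem:cone} in the Appendix and the density bound,
\begin{align*}
\limsup_n\PP(\mathcal C_R)&\le C_DR^6L^{-3/2}=C_DR^6\eps,\\
\limsup_n\PP\big(\mathcal C_R,\text{ (R1) fails at }R/2\big)&\le\eps\,O(R^{-\infty}).
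\end{align*}
The event $E_n$ and conditions (R2), (R3) are independent of $(H,G_1,G_2)$. Moreover $R_*=R>R_0$ forces $R/2$ to be irregular. Using Cauchy--Schwarz for the events on $I$, the contribution of $\mathcal E^c\cap\{R_*=R\}$ is therefore at most $(5R)^4\zeta^{1/2}\eps\,O(R^{-\infty})$ in the limit. Summing over $R$ finishes the proof.
\end{proof}

Let $N_\eps$ be the number of points of $\cS$ in the highest $\eps$-slab that meets $\cS$. A first consequence is that this slab holds a negligible part of the sample.

\begin{corollary}\label{cor:top}
We have $\lim_{\eps\to0}\limsup_n n^{-1/3}\,\hE N_\eps=0$.
\end{corollary}

\begin{proof}
Apply \eqref{eq:s3} with $A=I$, $\rho=1$ on and below $I$, and $\rho=0$ above. This gives
\[
n^{-1/3}\hE N_\eps=n^{-1}\sum_I\E|\Gamma_1\cap\Gamma_2\cap I|,
\]
where $\Gamma_1,\Gamma_2$ are the two geodesics attached to $I$ in the previous proof. The part outside $\cR_D$ contributes at most $n^{-1}\E|\Gamma\setminus\cR_D|$, which is small for large $D$ by Proposition \ref{prop:DL}(a). For large $n$, any path has length at most $2\eps n$ in a box. By Proposition \ref{prop:replica}, both geodesics meet a given box of $\mathcal B_{\eps,D}$ with upper limiting probability at most $C_D\eps$. By \eqref{eq:count}, the part inside $\cR_D$ contributes at most $C_D\eps^{1/3}$.
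\end{proof}

\section{A stable skeleton for geodesics}\label{sec:skeleton}

Here we work with a single slab of $r$ lines, and put $N=r^{2/3}$. A \emph{$K$-crossing} is a geodesic of $B$ from $(x,0)$ to $(r+y,r)$, for some $|x|,|y|\le KN$. The aim is to find, from a noisy copy of the environment, a set of length $O(r)$ that captures a positive fraction of every $K$-crossing.

\begin{proposition}\label{prop:skeleton}
For all $K\ge1$ and $\zeta>0$ there are $\kappa\in(0,1)$ and $\Lambda<\infty$ such that the following holds for all large $r$. Let $\tilde B$ be a $\rho$-copy of $B$ with constant $\rho\ge1-\kappa r^{-1/3}$. There is a random set
\[
\Xi\subset\{(z,k):1\le k\le r,\ |z-k|\le\Lambda N\},\qquad|\Xi|\le\Lambda r,
\]
determined by $(\tilde B_k)_{1\le k\le r}$, such that with probability at least $1-\zeta$ every $K$-crossing $\gamma$ satisfies $|\gamma\cap\Xi|\ge r/\Lambda$.
\end{proposition}

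We first fix a level $m\in[r/3,2r/3]$. On this level we write positions as $m+Nx$, and refer to $x$ as the \emph{reduced position}. For $|\theta|<\sqrt N$ set
\[
\mathsf h^\theta(x)=N^{-1/2}\big(h_m^{\theta/\sqrt N}(m+Nx)-Nx\big),\qquad
\mathsf g^\theta(x)=N^{-1/2}\big(g_m^{\theta/\sqrt N}(m+Nx)+Nx\big),
\]
recentred to vanish at $0$. These two families are independent. They consist of Brownian motions with drift $\theta$, and any two members of one family form a queueing pair. The laws of these pairs do not depend on $r$ or $m$. Put $Z^\theta=\mathsf h^\theta+\mathsf g^\theta$ and $Z=Z^0$. Tildes denote the same objects built from $\tilde B$. A \emph{$\delta$-peak} of $Z$ is a point $X$ that maximises $Z$ on $[X-\delta,X+\delta]$.

The first lemma places all crossings at peaks of the single profile $Z$.

\begin{lemma}\label{lem:peak}
For all $K,\zeta$ there are $D$ and $\delta\in(0,1)$ such that the following holds for large $r$, uniformly in $m$. With probability at least $1-\zeta$, the reduced position of every $K$-crossing is a $\delta$-peak of $Z$ in $[-D,D]$.
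\end{lemma}

\begin{proof}
By ordering and Proposition \ref{prop:DL}(a), we can choose $D$ so that all these positions lie in $[-D,D]$ with probability at least $1-\zeta/3$.

Apply Lemma \ref{lem:sandwich} to the extreme starting and ending points, with $\mu=\Theta/\sqrt N$ and $k\in\{m,r-m\}$. Here $\mu^3k\ge\Theta^3/3$ and $\mu k/4\ge\Theta N/12$. Take $\Theta$ large. By \eqref{eq:quad}, with probability at least $1-\zeta/3$, every function
\[
N^{-1/2}\big(T(x,0;m+N\cdot,m)+T(m+N\cdot,m;r+y,r)\big),\qquad|x|,|y|\le KN,
\]
lies between $Z^{-\Theta}$ and $Z^\Theta$ in the order $\preceq$ on $[-D-1,D+1]$. The position of a crossing maximises one of these functions. It therefore belongs to the compact set
\[
\mathcal X=\Big\{X\in[-D,D]:\ Z^\Theta(X)=\max_{[X-1,X]}Z^\Theta,\quad Z^{-\Theta}(X)=\max_{[X,X+1]}Z^{-\Theta}\Big\}.
\]

We claim that $\mathcal X$ almost surely avoids the zero set of the queue length $q$ of $(\mathsf h^{-\Theta},\mathsf h^\Theta)$. Consider a cell $[x,x+w]$ and let $a=w^{0.49}$. Outside an event of probability $O(w^2)$, the oscillations of $Z^{\pm\Theta}$ and $q$ on the cell are at most $a$. If the cell then meets both $\mathcal X$ and $\{q=0\}$, we have
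\[
\max_{[x-1/2,x]}Z^\Theta\le Z^\Theta(x)+a,\qquad q(x)\le a,\qquad\max_{[x,x+1/2]}Z^{-\Theta}\le Z^{-\Theta}(x)+a .
\]
By (Q1) for both families, these three events are independent. Each has probability $O(a)$. Since $a^3=o(w)$, a union bound over cells proves the claim.

The same holds for $(\mathsf g^{-\Theta},\mathsf g^\Theta)$. So $\mathcal X$ is at a positive distance from the support of $d(Z^\Theta-Z^{-\Theta})$, and the law of this distance does not depend on $r$ or $m$. Choose $\delta\in(0,1)$ smaller than it with probability at least $1-\zeta/3$. On $[X-\delta,X+\delta]$ the functions $Z^{-\Theta}\preceq Z\preceq Z^\Theta$ then have the same increments, so each $X\in\mathcal X$ is a $\delta$-peak of $Z$.
\end{proof}

Close to a peak, even profiles with very different slopes agree.

\begin{lemma}\label{lem:flat}
Fix $D$ and $\delta$. For small $w$ and $\mu=w^{-0.43}$, the probability that $Z^\mu-Z^{-\mu}$ is non-constant on $[X-2w,X+2w]$ for some $\delta$-peak $X\in[-D,D]$ of $Z$ is at most $C_{D,\delta}\,w^{0.04}$.
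\end{lemma}

\begin{proof}
By (Q2) and the symmetry between the two families, it suffices to treat $\mathsf h^\mu-\mathsf h^0$. Let $A$ and $q$ be as in the definition of this queueing pair, so that
\[
q(x)=\sup_{y\le x}\big(\mathsf h^0(x)-\mathsf h^0(y)-A(x)+A(y)\big).
\]
The interval $[X-2w,X+2w]$ lies in a cell $[x,x+5w]$ with $x\in w\Z$. Let $a=w^{0.49}$. As before, up to an event of probability $O(w^2)$ per cell, we must have
\[
\max_{[x-\delta/2,x]}Z\le Z(x)+a,\qquad q(x)\le a,\qquad\max_{[x,x+\delta/2]}Z\le Z(x)+a .
\]
The third event is independent of the first two. The first is increasing in the increments of $\mathsf h^0$, and the second is decreasing in them. Apart from $\mathsf h^0$, they depend on the independent processes $\mathsf g^0$ and $A$ respectively. By the Harris inequality, the probability of all three is at most $C_\delta\,a\cdot\mu a\cdot a$. Summing over $O(1/w)$ cells gives the result.
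\end{proof}

It follows that near a peak, $Z$ is determined by a few lines, on which the noise has little effect. This makes peaks stable down to the microscopic scale.

\begin{lemma}\label{lem:stable}
For all $D,\zeta$ and $\delta\in(0,1)$ there is $\kappa\in(0,1)$ such that the following holds for large $r$, uniformly in $m$ and in $\rho\ge1-\kappa r^{-1/3}$. With probability at least $1-\zeta$, every $\delta$-peak of $Z$ in $[-D,D]$ is within $1/N$ of a $\delta/4$-peak of $\tilde Z$.
\end{lemma}

\begin{proof}
For $\ell\ge1/r$, $k=\lceil\ell r\rceil$ and $x_0\in\R$, define the local profile
\[
V_{\ell,x_0}(x)=N^{-1/2}\big(T(m+Nx_0-k,m-k;m+Nx,m)+T(m+Nx,m;m+Nx_0+k,m+k)\big).
\]
Let $0<\mu\le\sqrt N/2$. By Lemma \ref{lem:sandwich},
\begin{equation}\label{eq:a}
\PP\big(Z^{-\mu}\preceq V_{\ell,x_0}\preceq Z^\mu\text{ on }[x_0-\mu\ell/4,\,x_0+\mu\ell/4]\big)\ge1-4e^{-c\mu^3\ell}.
\end{equation}
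For $x$ in this interval, \eqref{eq:gauss} gives
\begin{equation}\label{eq:b}
\PP\big(|V_{\ell,x_0}(x)-\tilde V_{\ell,x_0}(x)|>u\big)\le4e^{-cu^2/(\kappa\ell)}.
\end{equation}

\emph{Step 1: small scales.} Let $J=[-D-2,D+2]$, and let $w_1\le\delta/4$ be a power of two. For powers of two $w\in[1/N,w_1]$ put $\ell=w^{5/4}$ and $\mu=w^{-0.43}$. If $w_1$ is small and $r$ is large, then
\[
\ell\ge1/r,\qquad\mu\le\sqrt N/2,\qquad\mu\ell/4\ge3w,\qquad\mu^3\ell=w^{-0.04}.
\]
Choose $w_1$ so small that, for every $\kappa\le1$, the following hold with probability at least $1-\zeta/2$, for all such $w$ and in both environments.
\begin{enumerate}
\item[(i)] $Z^\mu-Z^{-\mu}$ is constant within distance $2w$ of each $\delta/4$-peak of $Z$ in $J$.
\item[(ii)] The event in \eqref{eq:a} holds for all $x_0\in w\Z\cap J$.
\item[(iii)] $|V_{\ell,x_0}(x)-\tilde V_{\ell,x_0}(x)|\le w^{0.6}$ for these $x_0$ and all $x\in w^2\Z$ with $|x-x_0|\le3w$.
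\item[(iv)] $|Z(x)-Z(y)|\le w^{0.9}$ for $x,y\in J$ with $|x-y|\le w^2$.
\item[(v)] $Z(X)-Z(y)\ge\min(|y-X|,w_1)^{0.55}$ for each $\delta$-peak $X\in[-D,D]$ and $|y-X|\le\delta/2$.
\end{enumerate}
Item (i) is Lemma \ref{lem:flat}, summed over $w$. Items (ii) and (iii) follow from \eqref{eq:a} and \eqref{eq:b} by union bounds over polynomially many points in $1/w$. Item (iv) is the Brownian modulus of continuity. For (v), Brownian local maxima have distinct values, so there are finitely many $\delta$-peaks in $[-D,D]$ and each is a strict maximum on the smaller interval. On either side of a local maximum the path is locally absolutely continuous with respect to a reflected three-dimensional Bessel process. By the Dvoretzky--Erd\H os test, such a process exceeds $t^{0.55}$ for all small $t$.

\emph{Step 2: the macroscopic scale.} We claim that $\sup_J|Z-\tilde Z|\to0$ in probability as $\kappa\to0$, uniformly in large $r$. Take $\mu$ small and $\ell=\mu^{-4}$. The queue lengths are exponential with rate $2\mu$, so $Z^\mu-Z^{-\mu}$ is constant on $J$ with probability tending to one as $\mu\to0$. By \eqref{eq:a}, $Z$ then has the increments of $V_{\ell,0}$ on $J$ with probability tending to one, and likewise for $\tilde Z$. Now \eqref{eq:b} gives pointwise convergence as $\kappa\to0$. It is uniform because both processes are Brownian motions.

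Choose $\kappa$ so that $\sup_J|Z-\tilde Z|<w_1^{0.55}/2$ with probability at least $1-\zeta/2$.

\emph{Step 3: conclusion.} Work on the events of Steps 1 and 2. Let $X\in[-D,D]$ be a $\delta$-peak of $Z$, and let $\tilde X$ maximise $\tilde Z$ on $[X-\delta/2,X+\delta/2]$. By (v) and Step 2, $|X-\tilde X|\le w_1$. So $\tilde X$ is a $\delta/4$-peak of $\tilde Z$.

Suppose that $|X-\tilde X|>1/N$. Take the power of two $w$ with $w/2<|X-\tilde X|\le w$. Choose $x_0\in w\Z$ within $w/2$ of $X$, and $x,\tilde x\in w^2\Z$ within $w^2$ of $X,\tilde X$ respectively. Both $x$ and $\tilde x$ are within $2w$ of each of the two peaks. By (i) and (ii),
\[
Z(x)-Z(\tilde x)=V_{\ell,x_0}(x)-V_{\ell,x_0}(\tilde x),\qquad\tilde Z(x)-\tilde Z(\tilde x)=\tilde V_{\ell,x_0}(x)-\tilde V_{\ell,x_0}(\tilde x).
\]
Since $\tilde Z(X)\le\tilde Z(\tilde X)$, items (iii)--(v) give
\[
(w/2)^{0.55}\le\big(Z(X)-Z(\tilde X)\big)-\big(\tilde Z(X)-\tilde Z(\tilde X)\big)\le2w^{0.6}+4w^{0.9}.
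\]
This is false if $w_1$ was chosen small enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:skeleton}]
By Lemma \ref{lem:long} in the Appendix, there is an absolute $\alpha\in(0,1)$ with the following property. With probability tending to one, every $K$-crossing has $z_m-z_{m-1}\ge\alpha$ for at least $\alpha r$ levels $m\in[r/3,2r/3]$.

Apply Lemmas \ref{lem:peak} and \ref{lem:stable} with error probability $\alpha\zeta/8$, obtaining $D,\delta,\kappa$. Let $\Xi$ be the union of the segments
\[
[m+N\tilde X-2,\,m+N\tilde X+2]\times\{m\},
\]
over $m\in[r/3,2r/3]$ and the $\delta/4$-peaks $\tilde X\in[-D-1,D+1]$ of $\tilde Z$ at level $m$. These peaks are almost surely $\delta/4$-separated, so $|\Xi|\le C_{D,\delta}\,r$.

Call a level good if the conclusions of both lemmas hold there. By Markov's inequality, at most $\alpha r/2$ levels are bad with probability at least $1-\zeta/2$. At a good level, every $K$-crossing has length at least $\min(z_m-z_{m-1},1)$ in $\Xi$. Hence, for large $r$, all $K$-crossings have length at least $\alpha^2r/2$ in $\Xi$ with probability at least $1-\zeta$.

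The set $\Xi$ also depends on the lines of $\tilde B$ outside the slab. These are independent of both environments inside it. By Fubini's theorem we may freeze them at a deterministic value without decreasing the probability.
\end{proof}

\section{Brownian LPP: noise sensitivity}\label{sec:main}

We now combine Propositions \ref{prop:replica} and \ref{prop:skeleton} to exclude low degrees.

\begin{theorem}\label{thm:low}
Along any sequence with $n\to\infty$ and $n^{1/3}s_n\to\infty$, we have $\hE_n\,e^{-s_n\#\cS}\to0$.
\end{theorem}

\begin{proof}
Suppose not, and pass to a subsequence on which $\hE\,e^{-s\#\cS}\ge\eta>0$, where $s=s_n$. Define
\[
W_\eps=e^{-s(\#\cS-N_\eps)},\qquad p_n(\eps)=\hE\,W_\eps\in[0,\Var F_n].
\]
The partitions into slabs are nested, so $N_\eps$ and $p_n(\eps)$ decrease as $\eps$ decreases. We will find $c_*,\eps_0>0$ with the following property:
\begin{equation}\label{eq:drop}
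\text{for each }\eps\le\eps_0\text{ there is }\eps'<\eps\text{ with }p_n(\eps)-p_n(\eps')\ge c_*\text{ for all large }n.
\end{equation}
Iterating this more than $\sup_n\Var F_n/c_*$ times gives a contradiction.

\emph{Step 1: choice of constants.} By Lemma \ref{lem:local}, choose $D$ with $\hP(\cS\not\subset\cR_D)\le\eta/2$ for large $n$. Let $C_0$ be the product of the constants in \eqref{eq:count} and Proposition \ref{prop:replica}. Choose $K\ge1$ and $\zeta\in(0,1)$ with
\begin{equation}\label{eq:choice}
3C_0\big(K^{-2}+\zeta^{1/2}\big)\le\eta/8 .
\end{equation}
Let $\kappa,\Lambda$ be given by Proposition \ref{prop:skeleton} for $3K$ and $\zeta$. Take $\eps_0\le\eps_D$ with $\eps_0^{-2/3}>K$.

Now fix $\eps\le\eps_0$ and put $\sigma=\kappa(\eps n)^{-1/3}$. For large $n$ we have $\sigma\le\min(s,1)$.

\emph{Step 2: decomposition into boxes.} For an $\eps$-slab $I$, let $\rho_I$ equal $e^{-s}$ below $I$, $e^{-\sigma}$ on $I$, and $0$ above $I$. If $I$ is the highest slab meeting $\cS$, then
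\[
\rho_I(\cS)=W_\eps e^{-\sigma N_\eps}\ge e^{-s\#\cS}.
\]
Writing $I$ for the slab containing $Q$, we obtain
\[
\eta/2\le\sum_{Q\in\mathcal B_{\eps,D}}\hE\big[\rho_I(\cS);\,\cS\cap Q\ne\emptyset\big].
\]
Fix $Q$, let $\tilde B$ be a $\sqrt{\rho_I}$-copy of $B$, and use the notation of Section \ref{sec:replica}. Let $\cG\subset\cH$ be generated by $\tilde B$ and $\tilde B^Q$ on and below $I$. Then $\Phi(\tilde B)=\E[F(B)\mid\cG]$ and $\Phi(\tilde B^Q)=\E[F(B^Q)\mid\cG]$. By \eqref{eq:s2},
\begin{equation}\label{eq:ES}
\eta/2\le\eps^{2/3}\sum_{Q\in\mathcal B_{\eps,D}}\E\big[\E[\Delta\mid\cG]^2\big].
\end{equation}

\emph{Step 3: from boxes to overlap.} The slab $I$ has $r\sim\eps n$ lines. Translate Proposition \ref{prop:skeleton} to the position of $Q$. This gives a $\cG$-measurable set $\Xi_Q\subset I$, and a failure event $E_n$ of probability at most $\zeta$ that is determined by the environments on $I$. Let
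\[
\mathcal V_Q=\{|\Gamma\cap\Xi_Q|\ge r/\Lambda\}.
\]
If $0<Y\le K$, then $\Gamma\cap I$ is a translated $3K$-crossing, so $\mathcal V_Q$ or $E_n$ occurs. Therefore
\[
\Delta\le Y\le K\one_{\mathcal V_Q}+K^{-1}Y^2+\one_{E_n}Y^2 .
\]
Insert this in \eqref{eq:ES}. In the last two terms, Jensen's inequality lets us replace $\cG$ by $\cH$. By Proposition \ref{prop:replica}, \eqref{eq:count} and \eqref{eq:choice}, for large $n$,
\begin{equation}\label{eq:good}
\eta/4\le3K^2\eps^{2/3}\sum_{Q\in\mathcal B_{\eps,D}}\E\big[\PP(\mathcal V_Q\mid\cG)^2\big].
\end{equation}

Let $\pi_I(p)=\PP(p\in\Gamma\mid\tilde B)=\PP(p\in\Gamma\mid\cG)$. By Markov's inequality and Cauchy--Schwarz,
\[
\PP(\mathcal V_Q\mid\cG)^2\le\Big(\frac\Lambda r\int_{\Xi_Q}\pi_I\Big)^2\le\frac{\Lambda^3}r\int_{\Xi_Q}\pi_I^2 .
\]
Each point of $I$ belongs to $O(\Lambda)$ of the sets $\Xi_Q$. So \eqref{eq:good} and \eqref{eq:s3} give
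\[
\eta\le C_{K,\Lambda}(\eps n)^{-1/3}\,n^{-2/3}\sum_I\E\int_I\pi_I^2
=C_{K,\Lambda}\,\frac{\sigma e^{\sigma}}{\kappa}\,\hE\big[W_\eps N_\eps e^{-\sigma N_\eps}\big].
\]
Since $xe^{-x}\le1-e^{-x}$, there is $c_*>0$, \emph{not depending on $\eps$}, such that for large $n$
\[
\hE\big[W_\eps(1-e^{-\sigma N_\eps})\big]\ge2c_* .
\]

\emph{Step 4: the drop.} For $\eps'<\eps$, using $s\ge\sigma$,
\[
p_n(\eps)-p_n(\eps')=\hE\big[W_\eps\big(1-e^{-s(N_\eps-N_{\eps'})}\big)\big]\ge\hE\big[W_\eps(1-e^{-\sigma N_\eps})\big]-\sigma\,\hE N_{\eps'}.
\]
By Corollary \ref{cor:top}, we can choose $\eps'$ so that $\sigma\,\hE N_{\eps'}\le c_*$ for large $n$. This proves \eqref{eq:drop}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectrum}]
Since $\hE\,\#\cS=n^{1/3}$, we have $\hP(\#\cS>n^{1/3}/\delta)\le\delta$. Also $\hP(\#\cS<\delta n^{1/3})\le e\,\hE\,e^{-s\#\cS}$ with $s=\delta^{-1}n^{-1/3}$. By Theorem \ref{thm:low}, this tends to zero along every sequence with $\delta\to0$ and $n\to\infty$. Divide by $\Var F_n$, which has a positive limit.
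\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:s1}, the correlation equals $\hE\,e^{-s_n\#\cS}/\Var F_n$. Theorem \ref{thm:spectrum} says that $n^{-1/3}\#\cS$ is tight in $(0,\infty)$ under the normalised spectral measure. Both equivalences follow.

Now let $n^{1/3}s_n\to\infty$. For $u=(x,t;y,t')$, Brownian scaling turns $\cL_n(u)$ into an affine function of $M_k$ with $k\sim(t'-t)n$, and this scaling commutes with the noise. Hence
\[
c_n(u):=\Cov\big(\cL_n(u)(B),\cL_n(u)(B^{s_n})\big)\to0 .
\]
The noise operator is a positive semidefinite contraction, so for any $v$,
\[
\big|\Cov\big(\cL_n(u)(B),\cL_n(v)(B^{s_n})\big)\big|\le\big(c_n(u)\Var\cL_n(v)\big)^{1/2}\to0 .
\]
Take finitely many $X_i=\cL_n(u_i)(B)$ and $X'_j=\cL_n(v_j)(B^{s_n})$. All are increasing functions of the increments of $B$ and $B'$. If $f,g$ are $1$-Lipschitz in each variable, then $\sum_iX_i\pm f(X)$ and $\sum_jX'_j\pm g(X')$ are increasing as well. The Harris inequality gives Newman's bound \cite{New},
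\begin{equation}\label{eq:newman}
\big|\Cov\big(f(X),g(X')\big)\big|\le\sum_{i,j}\Cov(X_i,X'_j),
\end{equation}
and the right side tends to zero. The pair of landscapes is tight by Proposition \ref{prop:DL}(a), and every limit point has independent components.
\end{proof}

\section{Future directions and applications}\label{sec:appl}

Theorem \ref{thm:main} passes to every observable that converges jointly with the landscape to a function of it. For example, when $n^{1/3}s_n\to\infty$, the geodesics $\Gamma(B)$ and $\Gamma(B^{s_n})$ converge to independent directed geodesics. For continuous initial data $h_0$ on a compact interval, the two versions of $\max_x(h_0(x)+\cL_n(x,0;\cdot,1))$ converge to independent copies of the KPZ fixed point. We give two further applications.

\subsection{Mixing of the limiting dynamics}
Let $(B^s)_{s\in\R}$ now denote the stationary Ornstein--Uhlenbeck evolution of the environment.

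\begin{corollary}
Every subsequential limit, in finite-dimensional distributions, of the process $\tau\mapsto\cL_n(B^{\tau n^{-1/3}})$ is a stationary mixing process of directed landscapes.
\end{corollary}

\begin{proof}
At finitely many times, the environments are linear combinations of independent environments with non-negative coefficients. So \eqref{eq:newman} applies to any two finite families of passage values. By Theorem \ref{thm:spectrum}, the upper limit in $n$ of its right side tends to zero as the time separation of the two families tends to infinity.
\end{proof}

\subsection{Block resampling}
Split $\mathbb X$ into the blocks $[j,j+1)\times\{k\}$, and let $B^{[s]}$ be obtained by resampling each block independently with probability $1-e^{-s}$.

\begin{corollary}
The correlation of $M_n(B)$ and $M_n(B^{[s_n]})$ tends to $0$ if and only if $n^{1/3}s_n\to\infty$, and tends to $1$ if and only if $n^{1/3}s_n\to0$.
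\end{corollary}

\begin{proof}
By \eqref{eq:s1}, the covariance for $F$ is $\hE\,e^{-s_n\mathcal N}$, where $\mathcal N\le\#\cS$ is the number of blocks met by $\cS$. Put $n_b=\#(\cS\cap b)$ for a block $b$. By Theorem \ref{thm:spectrum}, it suffices to show that
\begin{equation}\label{eq:block}
\lim_{\sigma\to0}\ \sup_n\ n^{-1/3}\,\hE\sum_bn_b\one\{n_b>1+1/\sigma\}=0 .
\end{equation}
Let $\Gamma^b$ be the geodesic in a $\rho$-copy with $\rho=e^{-\sigma}$ on $b$ and $\rho=1$ elsewhere. By \eqref{eq:s3},
\[
\hE\big[n_b(1-e^{-\sigma(n_b-1)})\big]=\tfrac12n^{-2/3}\,\E|(\Gamma\triangle\Gamma^b)\cap b| .
\]
Cut $b$ into $J$ equal pieces $e$. Both geodesics meet $b$ in an interval, so
\[
|(\Gamma\triangle\Gamma^b)\cap b|\le\sum_e\big||\Gamma\cap e|-|\Gamma^b\cap e|\big|+\frac4J\one\{(\Gamma\cup\Gamma^b)\cap b\neq\emptyset\}.
\]

Approximate $M_n$ by $\Psi=\beta^{-1}\log\sum_\gamma e^{\beta B(\gamma)}$, where $B(\gamma)$ is the sum in \eqref{eq:T} and $\gamma$ runs over paths with jumps on a fine grid. This is a smooth convex function of finitely many standard Gaussian variables. As $\beta\to\infty$ and then the mesh tends to zero, its derivative $\partial_e\Psi$ in the direction $\one_e$ converges to $|\Gamma\cap e|$.

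Interpolate between the two environments along a circular arc. This bounds the expected absolute change of $\partial_e\Psi$ by $\sqrt{2\sigma}\,\E\|\nabla_b\partial_e\Psi\|$, where $\nabla_b$ is the gradient in the variables of $b$. By convexity, $\|\nabla_b\partial_e\Psi\|\le\operatorname{tr}\nabla_b^2\Psi$. Gaussian integration by parts gives
\[
\sum_b\E\operatorname{tr}\nabla_b^2\Psi=\E\langle dB,\nabla\Psi\rangle\le\E M_n\le Cn .
\]
A path meets at most $3n$ blocks, so $\sum_b\E|(\Gamma\triangle\Gamma^b)\cap b|\le Cn(J\sqrt\sigma+1/J)$. Taking $J=\lceil\sigma^{-1/4}\rceil$ proves \eqref{eq:block}.
\end{proof}

Our proof gives no rate for the decay of the correlation at time $\tau n^{-1/3}$ as $\tau\to\infty$. Treating the two profiles as independent on scales larger than $\tau^{-2}$ suggests the order $1/\tau$, but we have not proved this. It would also be natural to adapt the argument to exponential last passage percolation, where the inputs of Section \ref{sec:prelim} have analogues.

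\section{Appendix}

\subsection{A cone estimate with a moving boundary}

\begin{lemma}\label{lem:cone}
Let $W_0,W_1,W_2$ be independent rate two Brownian motions started at $0$. For $a\ge1$ and $T>0$,
\[
\PP\big(W_0(t)+W_i(t)\le a+t^{1/4}\text{ for }0\le t\le T,\ i=1,2\big)\le Ca^{3/2}T^{-3/4}.
\]
\end{lemma}

\begin{proof}
The two sums have correlation $1/2$. A linear map turns them into a standard planar Brownian motion, and turns a quadrant into a cone of angle $2\pi/3$. By \cite{Spi},
\begin{equation}\label{eq:spitzer}
\PP\big(W_0+W_i\le a\text{ on }[0,T],\ i=1,2\big)\asymp\min(1,a^{3/2}T^{-3/4}).
\end{equation}
By scaling we may assume that $a=1$ and $T\ge1$. Put $f(t)=2(1+t)^{1/4}-2$, so that $1+t^{1/4}\le2+f(t)$. Let $A_\lambda$ be the event that both sums stay below $2+\lambda f$ on $[0,T]$. Gaussian measures are log-concave, so $\lambda\mapsto\log\PP(A_\lambda)$ is concave. The Cameron--Martin formula for $W_0$ gives its derivative at $0$, whence
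\begin{equation}\label{eq:tangent}
\log\frac{\PP(A_1)}{\PP(A_0)}\le-\frac12\,\E\Big[\int_0^Tf'\,dW_0\,\Big|\,A_0\Big].
\end{equation}

We claim that $\E\big[|W_0(t)|\bigm|A_0\big]\le C(1+t)^{23/40}$ for $t\le T$. For $t\ge T/2$ this follows from \eqref{eq:spitzer} and H\"older's inequality with exponents $10$ and $10/9$. For $t\le T/2$, let $\Sigma=2+\sum_j|W_j(t)|$. The Markov property and the same H\"older inequality give
\begin{align*}
\E\big[|W_0(t)|;A_0\big]&\le CT^{-3/4}\,\E\big[\Sigma^{5/2};\ W_0+W_i\le2\text{ on }[0,t],\ i=1,2\big]\\
&\le CT^{-3/4}(1+t)^{5/4-27/40},
\end{align*}
which proves the claim. Integrate by parts in \eqref{eq:tangent}. Since $f'(t)\le(1+t)^{-3/4}$ and $|f''(t)|\le(1+t)^{-7/4}$, its right side is bounded uniformly in $T$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:sandwich}}\label{app:exit}
We follow the method of \cite{EJS}. By symmetry it is enough to treat $h$, and we may translate so that $x_0=m=k$. Write $T(y;x)=T(y,0;x,k)$.

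Fix $x>0$ and an independent two-sided Brownian motion $W$. For $a,b>0$ let
\[
H^a_-=\max_{y\le0}\big(W(y)+ay+T(y;x)\big),\qquad H^b_+=\max_{0\le y\le x}\big(W(y)+by+T(y;x)\big),
\]
and $H^{a,b}=\max(H_-^a,H_+^b)$. Then $H^a_-$ decreases in $a$, and $H^b_+$ increases in $b$. Change the drift on $[0,x]$ from $b$ to $a$ and use the Gamma law in Proposition \ref{prop:buse}. For $a,b\in[1/2,3/2]$ this gives
\[
\E\,e^{(a-b)H^{a,b}}=(a/b)^ke^{(a^2-b^2)x/2}=\exp\int_b^a\psi,\qquad\psi(z)=k/z+xz .
\]
The function $\psi$ is minimal at $z_*=\sqrt{k/x}$, and $\psi''\ge k/2$ on $[1/2,3/2]$. Put $\nu=\mu/4$.

First take $\lambda=1+\mu$ and $x=k-\mu k/4$, so that $z_*\le\lambda-2\nu$. Set $a=\lambda-\nu$ and $b=\lambda-2\nu$. On $\{H^\lambda_-\ge H^\lambda_+\}$ we have $H^{a,b}=H^{a,\lambda}$. By Cauchy--Schwarz,
\[
\PP(H^\lambda_-\ge H^\lambda_+)^2\le\E\,e^{\nu H^{a,b}}\,\E\,e^{-\nu H^{a,\lambda}}=\exp\Big(\int_b^a\psi-\int_a^\lambda\psi\Big)\le e^{-ck\mu^3}.
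\]
Next take $\lambda=1-\mu$ and $x=k+\mu k/4$, so that $z_*\ge\lambda+2\nu$. Set $b=\lambda+\nu$ and $a=\lambda+2\nu$. On $\{H^\lambda_+\ge H^\lambda_-\}$ we have $H^{a,b}=H^{\lambda,b}$, and the same computation gives the same bound.

Maximisers in \eqref{eq:evol} are monotone in $x$. So, outside these two events and throughout the interval of the lemma, the maximisers for $h_k^\mu$ are non-negative and those for $h_k^{-\mu}$ are non-positive. Let $x<x'$ lie in the interval, and let $y\ge0$ be a maximiser for $h^\mu_k(x)$. By \eqref{eq:quad},
\[
h_k^\mu(x')-h_k^\mu(x)\ge T(y;x')-T(y;x)\ge T(0;x')-T(0;x).
\]
A maximiser for $h_k^{-\mu}(x')$ gives the other inequality in the same way. \qed

\subsection{Geodesics have many long segments}

\begin{lemma}\label{lem:long}
There is an absolute $\alpha\in(0,1)$ such that the following holds for each $K$, with probability tending to one as $r\to\infty$. Every $K$-crossing has $z_m-z_{m-1}\ge\alpha$ for at least $\alpha r$ levels $m\in[r/3,2r/3]$.
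\end{lemma}

\begin{proof}
Consider the part of a crossing on the $k\sim r/3$ lines with index in $(r/3,2r/3]$. By ordering and Proposition \ref{prop:DL}(a), with probability tending to one all these parts lie in a fixed horizontal range of length $2k$, and have weight at least $k$.

Let $\phi(d)=\max(d^{1/4},d^{1/2})$. For integers $i\le j$, let
\[
\xi_m(i,j)=\sup\Big\{\frac{|B_m(y)-B_m(x)|}{\phi(y-x)}:\ x<y,\ \lfloor x\rfloor=i,\ \lfloor y\rfloor=j\Big\}.
\]
These variables are independent in $m$, and $\E\exp(c\,\xi_m(i,j)^2)\le2$ for an absolute $c$. For a path put $\xi_m=\xi_m(\lfloor z_{m-1}\rfloor,\lfloor z_m\rfloor)$. A set $A$ of $a$ lines, together with the non-decreasing sequence of $2a$ integer endpoints on them, can be chosen in at most $\exp(Ca\log(Ck/a))$ ways. Fix $\beta\in(0,1)$. By a union bound, with probability tending to one,
\[
\sum_{m\in A}\xi_m^2\le Ca\log(Ck/a)
\]
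for all paths in the range and all $A$ of size $a\in\{k,\lceil\beta k\rceil\}$.

Suppose that a path has fewer than $\beta k$ segments of length at least $\beta$, and let $A$, of size $\lceil\beta k\rceil$, contain their lines. By Cauchy--Schwarz, its weight is at most
\[
\beta^{1/4}\sum_m\xi_m+\Big(\sum_{m\in A}\xi_m^2\Big)^{1/2}\Big(\sum_{m\in A}(1+z_m-z_{m-1})\Big)^{1/2}\le Ck\Big(\beta^{1/4}+\sqrt{\beta\log(C/\beta)}\Big).
\]
For a small absolute $\beta$ this is less than $k$. Take $\alpha=\beta/4$.
\end{proof}

\end{document}
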